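# Asymptotic stability of the degree-one abelian Higgs vortex for all couplings outside a discrete set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the degree-one vortex of the $(1+2)$-dimensional abelian Higgs model is asymptotically stable under small equivariant perturbations in the energy space, for every coupling $\lambda>0$ outside a discrete set. This covers both the type I and the type II regime. Asymptotic stability was previously known only at the self-dual coupling $\lambda=1$, for smooth weighted data, and by a computer-assisted argument. Our proof uses no numerics. The Fermi golden rule is verified for every internal mode by following the mode in $\lambda$ until it reaches the continuous spectrum. The nonlinear analysis rests on a virial estimate with a parabolically expanding multiplier.

## 1. Introduction

Lührmann, Palacios, Pusateri, Schlag and Shahshahani [LPPSS1, LPPSS2, LPPSS3] recently proved that the degree-one vortex at the coupling $\lambda=1$ is asymptotically stable under small, smooth, localized equivariant perturbations. Two ingredients tie their proof to this value of $\lambda$. The linear theory in [LPPSS2] is built on the Bogomolny factorization, and the spectral hypotheses, including the Fermi golden rule, are certified in [LPPSS1] by interval arithmetic. The vortex exists and is orbitally stable for every $\lambda>0$. This paper treats its asymptotic stability over that whole range.

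### 1.1. The vortex profiles and linearization

With $D=\nabla-iA$ and $F=dA$, the action is
$$\int_{\mathbb R^{1+2}}\Big(\tfrac14F_{\mu\nu}F^{\mu\nu}+\tfrac12D_\mu\phi\,\overline{D^\mu\phi}+\tfrac\lambda8(1-|\phi|^2)^2\Big)\,dx\,dt .$$
The degree-one vortex is the static solution $(U(r)e^{i\theta},a(r)\,d\theta)$. In terms of $b=(1-a)/r$ and $B=a'/r$ it solves
$$-\Delta U+b^2U=\tfrac\lambda2(1-U^2)U,\qquad B'=-U^2b,\tag{1.1}$$
with $U=a=0$ at $r=0$ and $U,a\to1$ at infinity. The solution exists [BC] and is unique [Mu]. It satisfies $0<U,a<1$ and $U',B>0$, and its limits are attained exponentially fast.

We write $\operatorname{div}f=f'+f/r$. Inner products, norms $\|\cdot\|$, and integrals without a differential refer to the measure $r\,dr$. The space $H$ has the norm $\|f\|_H^2=\|f'\|^2+\|f/r\|^2+\|f\|^2$, and $|f(r)|^2\lesssim\langle r\rangle^{-1}\|f\|_H^2$.

An equivariant perturbation has the form
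$$\phi=(U+\alpha+i\beta)e^{i\theta},\qquad A=A_0\,dt+c\,dr+(a+r\gamma)\,d\theta .$$
Put $v=(\alpha,\gamma,\beta,c)$. Define the momentum $p$ by $D_0\phi=(p_\alpha+ip_\beta)e^{i\theta}$, $p_\gamma=\partial_t\gamma$ and $p_c=\partial_tc-A_0'$. Set
$$G\chi=(0,0,U\chi,\chi'),\qquad G^*v=U\beta-\operatorname{div}c,\qquad Jv=(-\beta,0,\alpha,0).$$
In Stuart's gauge [St] the field equations are
$$\partial_tv=p+GA_0+A_0Jv,\qquad \partial_tp=-\mathbf Mv+N(v)+A_0Jp,\tag{1.2}$$
$$G^*v=0,\qquad G^*p+Jv\cdot p=0 .\tag{1.3}$$
The constraints (1.3) are the gauge condition and Gauss' law. They determine $A_0$ through
$$(-\Delta+U^2+U\alpha)A_0=Jv\cdot p.\tag{1.4}$$
The linear operator is $\mathbf M=\mathbf L\oplus\mathbf L^{\rm o}$, where, with $L_2=-\Delta+r^{-2}+U^2$,
$$\mathbf L=\begin{pmatrix}-\Delta+b^2+\frac\lambda2(3U^2-1)&-2bU\\-2bU&L_2\end{pmatrix},\qquad \mathbf L^{\rm o}=\begin{pmatrix}-\Delta+b^2-\frac\lambda2(1-U^2)+U^2&2U'\\2U'&L_2\end{pmatrix}.$$
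The nonlinearity $N=N_2+N_3$ is minus the $L^2$ gradient of $\int(\mathcal P_3+\mathcal P_4)$, where
$$\begin{aligned}\mathcal P_3&=U\alpha\big(\gamma^2+c^2+\tfrac\lambda2(\alpha^2+\beta^2)\big)-b\gamma(\alpha^2+\beta^2)-c(\alpha\beta'-\beta\alpha'),\\ \mathcal P_4&=\tfrac12(\alpha^2+\beta^2)(\gamma^2+c^2)+\tfrac\lambda8(\alpha^2+\beta^2)^2 .\end{aligned}$$
Since $\mathbf MG=G(-\Delta+U^2)$, the operator $\mathbf M$ commutes with the orthogonal projection $\Pi=1-G(-\Delta+U^2)^{-1}G^*$ onto $\ker G^*$.

### 1.2. Main results

A subset of $(0,\infty)$ is called *discrete* if it has finitely many points in each compact subinterval.

**Theorem 1.1.** *There is a discrete set $\mathcal E\subset(0,\infty)$ with the following property. For every $\lambda\notin\mathcal E$ there is $\delta_0>0$ such that, if $(v,p)(0)$ satisfies (1.3) and*
$$\delta:=\|v(0)\|_H+\|p(0)\|\le\delta_0,$$
*then the solution of (1.2)–(1.3) is global, $\|v(t)\|_H+\|p(t)\|\lesssim\delta$ for all $t$, and for every $L>0$*
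$$\lim_{t\to\pm\infty}\Big(\|v(t)\|_{L^\infty}+\int_{r<L}\big(|v'|^2+r^{-2}|v|^2+|p|^2\big)(t)\Big)=0 .$$

In particular, $|\phi|\to U$ uniformly, and the electromagnetic field converges locally in $L^2$ to that of the vortex.

The theorem splits into a spectral statement and a nonlinear one. We call $(\alpha,\gamma)$ the *even* part of $v$ and $(\beta,c)$ the *odd* part, and we put $\nabla v=(v',\gamma/r,c/r)$. An *admissible solution at energy $\mu$* is a solution of $\mathbf Mv=\mu v$, $G^*v=0$ that is $O(r)$ at the origin. An *internal mode* is a nonzero admissible solution in $L^2$ that is either even with $\mu<\min(1,\lambda)$, or odd with $\mu<1$. The internal modes span a finite-dimensional space. Let $\mathbf Y_j$ be a real orthonormal basis consisting of modes, with energies $\mu_j=\omega_j^2$. Consider the following conditions.

- **(H1)** Every nonzero even or odd admissible solution with real energy and $\nabla v\in L^2$ is an internal mode.
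- **(H2)** The energies $\mu_j$ are distinct.
- **(H3)** For each $j$ we have $4\mu_j\ne1$, and there is a bounded even admissible solution $\Psi$ at energy $4\mu_j$ with $\langle N_2(\mathbf Y_j),\Psi\rangle\ne0$.

Condition (H1) excludes embedded eigenvalues and threshold resonances within each parity. Condition (H3) is the Fermi golden rule.

**Theorem 1.2.** *For every $\lambda>0$ all internal modes satisfy $\mu_j>\lambda/4$, and there are none if $\lambda\ge4$. Conditions (H1)–(H3) hold for all $\lambda$ outside a discrete set.*

**Theorem 1.3.** *If $\lambda\neq4$ and (H1)–(H3) hold, then the conclusion of Theorem 1.1 holds.*

Theorem 1.1 follows at once. We do not identify $\mathcal E$, and our set contains the mass resonance $\lambda=4$. We prove neither decay rates nor scattering, and we do not remove the equivariance assumption.

At $\lambda=1$, conditions (H1) and (H2) are proved by hand in Section 2, and (H3) is part of what is certified in [LPPSS1, Proposition 4.3]. With that input, Theorem 1.3 also gives asymptotic stability in the energy space at the self-dual coupling. The second eigenfunction listed in [LPPSS2, Theorem 1.1] lies in the range of $G$, so it is not an internal mode in our sense.

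### 1.3. Outline of the proofs of Theorems 1.2 and 1.3

An explicit positive supersolution gives $\mu_j>\lambda/4$, so the second harmonic of each mode lies in the continuous spectrum. The Fermi coefficient is piecewise analytic in $\lambda$. The difficulty is to show that it does not vanish identically, since we cannot compute it at any coupling.

We follow the eigenvalue $\mu(\lambda)$ until it is absorbed at a threshold. In two dimensions the eigenvalue equation there contains a logarithm. Consequently no nonzero holomorphic function of $(\lambda,\mu)$ vanishes on the branch near its end. If the Fermi coefficient vanished on the branch, it would therefore vanish with $\lambda$ and $\mu$ treated as independent variables. We continue this identity to $\lambda=4$, where one Higgs wave resonates with two gauge waves. There the coefficient has a square-root singularity, which is a contradiction.

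For Theorem 1.3 we use a virial estimate, corrected by a normal form. In two dimensions a multiplier of scale $R$ leaves an error $R^{-3}\delta^2$ per unit time. We make the error integrable by letting $R^2$ grow like the distance to a chosen sequence of times. A compactness argument for the space-time measure of the gradient then shows that the error disappears in the limit.

### 1.4. Related works

Linear and orbital stability for all $\lambda$ are due to Gustafson and Sigal [GS] and Gustafson [Gu]. The closest result to ours is [LPPSS3], which gives decay rates at $\lambda=1$ for weighted data of high regularity. Radiation from the internal mode at other couplings is studied numerically and perturbatively in [ABMNQ]. For the self-dual gradient flow see [Zh].

Radiation damping goes back to work including [Si, SW]; see [LP] for quadratic Klein–Gordon equations in three dimensions. Analyticity has been used to obtain generic Fermi golden rules when the coefficient is explicit, as in [KKS]. The logarithmic threshold law is classical [KS], and the argument with closed forms in Lemma 2.7 is modelled on Ax [Ax].

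The virial approach to internal modes comes from Kowalczyk, Martel and Muñoz [KMM]. Our damping functional is of the type used in [KM, CM]. Time-dependent Morawetz multipliers in low dimensions appear in [Na], radial virial estimates in two dimensions in [KwM], and normal forms for Klein–Gordon equations in [Sh].

### 1.5. Organization of the paper

Section 2 proves the lower bound on the spectrum and conditions (H1) and (H2). Section 3 proves (H3) and completes the proof of Theorem 1.2. Section 4 proves Theorem 1.3.

## 2. Spectral Theory

The operator $\mathbf L$ is invertible by [GS]; this also follows from Proposition 2.2. The analytic implicit function theorem, applied in exponentially weighted Sobolev spaces, therefore extends $(U,a)$ holomorphically to $\lambda$ near $(0,\infty)$, with locally uniform exponential decay (compare [Mu]). In Sections 2 and 3, a "point" is a real pair $(\lambda,\mu)$, and holomorphy refers to a complex neighbourhood of it.

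### 2.1. Solutions near infinity

Let $\mathcal R$ be the space of solutions of $\mathbf LY=\mu Y$ that are $O(r)$ at the origin. We identify it with $\mathbb C^2$ through $Y\mapsto Y'(0)$. For linear forms $\mathfrak f,\mathfrak g$ on $\mathcal R$, let $\mathfrak f\wedge\mathfrak g$ be their determinant, and define $\mathfrak g^\perp\in\mathcal R$ by $\mathfrak f(\mathfrak g^\perp)=\mathfrak f\wedge\mathfrak g$. The Wronskian $W(Y,\tilde Y)=r(Y\cdot\tilde Y'-Y'\cdot\tilde Y)$ vanishes on $\mathcal R$. Hence a solution lies in $\mathcal R$ exactly when its Wronskian with every element of $\mathcal R$ is zero.

At infinity, $\mathbf L$ differs from $\operatorname{diag}(-\Delta+\lambda,\,-\Delta+r^{-2}+1)$ by an exponentially small matrix. We label the two channels by their Bessel orders, $j=0$ for $\alpha$ and $j=1$ for $\gamma$, with unit vectors $e_j$. Put
$$x_0=\lambda-\mu,\qquad x_1=1-\mu .$$
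Channel $j$ is *closed* if $x_j>0$, and *open* otherwise. Let $u$ be the channel with the higher threshold and $l$ the other one. At $\lambda=1$ both choices are allowed. The free solutions are
$$\mathcal I_j=x_j^{-j/2}I_j(\sqrt{x_j}\,r),\qquad \mathcal K_j=x_j^{j/2}K_j(\sqrt{x_j}\,r)=\hat{\mathcal K}_j+\ell_j\mathcal I_j,$$
where $\mathcal I_j$ and $\hat{\mathcal K}_j$ are entire in $x_j$, and
$$\ell_0=-\tfrac12\log x_0,\qquad \ell_1=\tfrac12x_1\log x_1 .$$
At the thresholds, $\mathcal I_0=1$, $\hat{\mathcal K}_0=-\log r+\text{const}$, $\mathcal I_1=r/2$ and $\hat{\mathcal K}_1=1/r$.

Standard asymptotic integration [Co] gives the following facts. All coefficients are holomorphic in $(\lambda,\mu)$. The remainders may be differentiated, and $\sigma>0$ is locally uniform.

**(A)** Near a point where both channels are open, the components of $Y\in\mathcal R$ are
$$\mathfrak a_j(Y)\mathcal I_j+\mathfrak b_j(Y)\hat{\mathcal K}_j+O(e^{-\sigma r}).$$
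The four forms vanish simultaneously only at $Y=0$. Evaluating $W$ at infinity gives
$$\mathfrak c:=\mathfrak a_0\wedge\mathfrak b_0=-\mathfrak a_1\wedge\mathfrak b_1 .$$
In particular, $\mathfrak a_j=\mathfrak b_j=0$ is impossible for either $j$, since the other two forms would then be dependent.

**(B)** Near a point where $u$ is closed, there is a solution $F_u=\mathcal K_u\,(e_u+O(e^{-\sigma r}))$. Solutions with $W(F_u,Y)\ne0$ grow exponentially. Put
$$\mathfrak g_u=W(F_u,\cdot)|_{\mathcal R},\qquad \Phi=\mathfrak g_u^\perp .$$
Then $\mathfrak g_u=0$ if and only if $F_u\in\mathcal R$. Where (A) also applies, $\mathfrak g_u=\mathfrak a_u-\ell_u\mathfrak b_u$.

**(C)** Near a point where $u$ is closed and $l$ is open, the solutions with $W(F_u,Y)=0$ have the form
$$(\mathfrak a\,\mathcal I_l+\mathfrak b\,\hat{\mathcal K}_l)e_l+O(e^{-\sigma r}).$$
Here $\mathfrak a=\mathfrak b=0$ only for multiples of $F_u$. From now on, $\mathfrak a$ and $\mathfrak b$ without an index are the coefficients of $\Phi$.

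**(D)** With $\beta=Uq$, the odd admissible solutions are the solutions of
$$(rc)'=rU^2q,\qquad q'=(1-\mu U^{-2})c\tag{2.1}$$
that are regular at the origin. They are multiples of the solution with $q(0)=1$, which we also denote by $\Phi$. It has $c=\mathfrak a\,\mathcal I_1+\mathfrak b\,\hat{\mathcal K}_1+O(e^{-\sigma r})$ near points with $\mu\ge1$, where $(\mathfrak a,\mathfrak b)\ne0$.

An admissible solution has $\nabla v\in L^2$ exactly when it has no exponentially growing part, has no oscillating tail, and contains only the constant $\mathcal I_0$ or $\hat{\mathcal K}_1=1/r$ in a channel at its threshold.

### 2.2. A lower bound for the spectrum

**Lemma 2.1.** *We have $rU'<U$. The quantity $m=\int(1-U^2)$ satisfies $m\le2/\sqrt\lambda$ for $\lambda\ge1$, and $m\le3/\lambda$ for $\lambda\le1$.*

*Proof.* By (1.1), $(r^3(U/r)')'=-r^2U\big(r^{-2}-b^2+\frac\lambda2(1-U^2)\big)<0$. This gives the first claim.

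Let $e=U'-bU$ and $I=r\exp\int_1^rb\,ds$. Then $(Ie)'=IU\big(B-\frac\lambda2(1-U^2)\big)$, so
$$-\Big(\frac{(Ie)'}{IU}\Big)'+Ue=(1-\lambda)UU' .$$
Since $Ie$ vanishes at both ends, the maximum principle gives $e\ge0$ for $\lambda\le1$ and $e\le0$ for $\lambda\ge1$, as in [GS].

The function $\Xi=U'^2-b^2U^2$ satisfies $\Xi'+2\Xi/r=\big(\frac\lambda4(1-U^2)^2-B^2\big)'$. Integrating against $dr$ and against $r^2dr$ gives
$$B(0)^2-\tfrac\lambda4=2\int_0^\infty\Xi\,\frac{dr}r,\qquad \int B^2=\tfrac\lambda4\int(1-U^2)^2 .$$
From (1.1) we also have $\int(U'^2+b^2U^2)=\frac\lambda2\int U^2(1-U^2)$ and $\int(b^2U^2+B^2)=B(0)$. Hence
$$\tfrac\lambda2m=\int(U'^2+b^2U^2+2B^2).$$
If $\lambda\ge1$, then $\Xi\le0$, so the right side is at most $2B(0)\le\sqrt\lambda$. If $\lambda\le1$, then $(B+U^2/2)'=Ue\ge0$ gives $B(0)\le\frac12$. Also $\int U'^2\le\int_0^\infty UU'dr=\frac12$. The right side is then at most $\frac32$. ∎

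**Proposition 2.2.** *Let $\mu_*=\min(\lambda/4,1)$. There is no nonzero admissible solution with $\nabla v\in L^2$ and $\mu\le\mu_*$. If $\lambda\ge1$, there is no odd one with $\mu\le1$.*

*Proof.* Lemma 2.1 gives $\mu_*m\le1$.

*Even solutions.* The pair $(sU(sr),sb(sr))$ solves (1.1) with $1-U^2$ replaced by $s^2-U^2$. Differentiating at $s=1$ gives
$$\mathbf L(U+rU',\,a')=(\lambda U,0).$$
Let $\varphi$ be the bounded solution of $-\varphi''-3\varphi'/r=B+\mu_*(1-U^2)$ that vanishes at infinity. It is positive and decreasing, and $\varphi(0)=\frac12(1+\mu_*m)\le1$. Consider the positive vector
$$\hat Y=(U+rU',\ a'+\mu_*r\varphi).$$
Then $(\mathbf L-\mu_*)\hat Y=(f_0,f_1)$, where
$$\begin{aligned}f_0&=U\big[\lambda-\mu_*\big(1+rU'/U+2(1-a)\varphi\big)\big]>U(\lambda-4\mu_*)\ge0,\\ f_1&=\mu_*r\big[\mu_*(1-U^2)(1-\varphi)+(1-\mu_*)U^2\varphi\big]\ge0 .\end{aligned}$$
For $Y=(h_0\hat Y_0,h_1\hat Y_1)$ with compact support in $(0,\infty)$,
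$$\langle(\mathbf L-\mu_*)Y,Y\rangle=\int\Big(\sum_j\big(\hat Y_j^2h_j'^2+f_j\hat Y_jh_j^2\big)+2bU\hat Y_0\hat Y_1(h_0-h_1)^2\Big)\ge\int\frac{f_0}{\hat Y_0}Y_0^2 .$$
The inequality extends to $H$ by density. A solution $Y$ as in the statement is $O(1/r)$ at infinity. For cutoffs $\chi_L=\chi(r/L)$ we therefore have $\langle(\mathbf L-\mu)\chi_LY,\chi_LY\rangle=\|\chi_L'Y\|^2\to0$. Thus $Y_0=0$, and the first equation then gives $Y_1=0$.

*Odd solutions.* In both cases of the statement, $\mu\le1$ and $\mu m\le2$. Consider (2.1) with $q(0)=1$. As long as $U^2<\mu$ and $q>0$, the function $q$ decreases and $0<c<rU^2/2$. Hence $-q'<\frac\mu2r(1-U^2)$ there, and $q$ loses strictly less than $\mu m/2\le1$ in total. Once $U^2\ge\mu$, the function $q$ increases. So $\inf q>0$, and $c\gtrsim r$ at infinity. ∎

### 2.3. The self-dual coupling

**Lemma 2.3.** *Let $\lambda=1$. If $\mu<1$, then $\mathfrak g_0\ne0$ and $\mathfrak g_1\ne0$. If $\mu=1$, then $\mathfrak c\ne0$ and $\mathfrak b_0\wedge\mathfrak a_1\ne0$.*

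*Proof.* Here $U'=bU$ and $2B=1-U^2$. Let $\mathcal L_1=-\Delta+(2-a)^2r^{-2}+\frac12(1+U^2)$, so that $\mathcal L_1(rU)=rU$. Let $f$ and $\psi$ be regular solutions of $\mathcal L_1f=\mu f$ and $(-\Delta+U^2)\psi=\mu\psi$, positive near the origin. By the factorization in [LPPSS2, §1.3],
$$Y^1=(\operatorname{div}f+bf,\,-Uf),\qquad Y^2=(U\psi,-\psi')$$
belong to $\mathcal R$.

For $\mu<1$, Sturm comparison shows that $f/(rU)$ increases. So $f$ and both components of $Y^1$ grow like $r^{-1/2}e^{r\sqrt{1-\mu}}$. This proves the first claim.

For $\mu=1$, up to exponentially small terms, $Y^1=(2,-r)$ and $Y^2=(\text{const}+k\hat{\mathcal K}_0,\ k/r)$ for some $k$. On this pair both determinants equal $2k$.

Suppose $k=0$. Then $h=-r\psi'$ vanishes at both ends. As a function of $a\in(0,1)$ it satisfies $dh/da=2\psi$, and so $-d(dh/da)=2h\,dr/r$. The Dirichlet Green function of $-d^2/da^2$ is bounded by $a(1-a)$. Therefore
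$$1\le2\int_0^\infty a(1-a)\frac{dr}r=2\int_0^1\frac aU\,dU .$$
This is impossible, because $a<U^2$. Indeed, $a<r^2/4$, so wherever $U^2\le a$ we have
$$(U^2-a)'=2U^2b-rB\le(1-a)\big(2a/r-r/2\big)<0 .$$
If this happened anywhere, $U^2-a$ could not tend to zero. ∎

By connectedness, $\mathfrak c$ does not vanish identically near any point where both channels are open.

### 2.4. Embedded eigenvalues and thresholds

We use the following observation repeatedly. If $f_0,f_1$ are analytic at $0$, and $f_0(s)+f_1(s)\log s$ has zeros accumulating at $0^+$, then $f_0\equiv f_1\equiv0$.

**Lemma 2.4.** *Let $P$ be a point with $x_j=0$. Let $f\not\equiv0$, $\mathfrak a$ and $\mathfrak b$ be holomorphic near $P$, the last two possibly vector valued. Suppose that $f=0$ and $\mathfrak a=\ell_j\mathfrak b$ at points $P_n\to P$ with $x_j>0$. Then $\mathfrak a=\mathfrak b=0$ at infinitely many $P_n$.*

*Proof.* By Puiseux's theorem, infinitely many $P_n$ lie on one analytic arc $P(s)$, $s\ge0$, with $P(0)=P$. On this arc $x_j$ is a power of $s$ times a positive analytic function. The observation above, applied to $\mathfrak a-\ell_j\mathfrak b$, gives $\mathfrak a=\mathfrak b=0$ on the arc. ∎

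**Proposition 2.5.** *The set $\mathcal Z=\{\mu<\max(1,\lambda):\ \mathfrak g_u=0\}$ has no accumulation point in $(0,\infty)\times\mathbb R$.*

*Proof.* Near the upper threshold, $\mathfrak g_u=0$ means $\mathfrak a_u=\ell_u\mathfrak b_u$, which implies $\mathfrak c=0$. Accumulation there contradicts Lemma 2.4 and (A). Accumulation at $\lambda=1$, $\mu<1$ contradicts Lemma 2.3.

Consider the complex zero set of $\mathfrak g_u$ near any other point. If $\lambda$ is real and $\mathfrak g_u=0$, then $F_u$ is an $L^2$ eigenfunction, so $\mu$ is real and positive. Hence the zero set has dimension at most one, and it contains no piece of a line $\lambda=\text{const}$. Parametrize a one-dimensional component by $\lambda=\lambda_0+s^n$, $\mu=\mu(s)$. Since $\mu(s)$ is real whenever $s^n$ is real, $\mu$ is a real power series in $s^n$. So near an accumulation point, $\mathcal Z$ is a finite union of analytic graphs over $\lambda$.

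Continue one such graph towards $\lambda=1$ as far as possible. It is bounded, and a limit point at its end is again an accumulation point of $\mathcal Z$. By the first paragraph this point is neither on the upper threshold nor on $\lambda=1$. By the second paragraph the graph extends past it, a contradiction. ∎

**Corollary 2.6.** *Condition (H1) holds at $\lambda=1$, and outside a discrete set.*

*Proof.* Let $Y$ be an even solution violating (H1). By (A), $\mu\le\max(1,\lambda)$. The point $(1,1)$ is excluded because $\mathfrak b_0\wedge\mathfrak a_1\neq0$ there. Let $\lambda\neq1$.

If $\mu$ lies strictly between the thresholds, then $Y$ is a multiple of $F_u$, and $(\lambda,\mu)\in\mathcal Z$.

At the upper threshold, $\mathfrak a_l(Y)=\mathfrak b_l(Y)=0$, so $\mathfrak c(\lambda,\max(1,\lambda))=0$. This function is analytic on $(0,1]$ and on $[1,\infty)$, and it is nonzero at $1$.

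At the lower threshold, either $\Phi=0$ or $Y$ is a multiple of $\Phi$. Thus $\mathfrak b(\lambda,\lambda)=0$ if $\lambda<1$, and $\mathfrak a(\lambda,1)=0$ if $\lambda>1$. These functions are analytic on $(0,1)$ and $(1,\infty)$ respectively. Near $\lambda=1$ they equal
$$\mathfrak b_0\wedge(\mathfrak a_1-\ell_1\mathfrak b_1)\qquad\text{and}\qquad \mathfrak a_1\wedge(\mathfrak a_0-\ell_0\mathfrak b_0).$$
Since $\ell_1\to0$ and $\ell_0\to\infty$, Lemma 2.3 shows that neither vanishes near $\lambda=1$.

An odd violation requires $\mu=1$ and $\mathfrak a(\lambda,1)=0$. This function is analytic on $(0,\infty)$, and it is nonzero for $\lambda\ge1$ by Proposition 2.2. ∎

### 2.5. Branches of eigenvalues

The operators $\mathbf M$ differ from one another by bounded potentials that are analytic in $\lambda$, and $\Pi$ is analytic as well. By Rellich's theorem [Ka], the internal energies of each parity form analytic branches $\mu(\lambda)$. Their slopes are bounded over compact sets of couplings. Their eigenfunctions are analytic in $\lambda$, with locally uniform exponential decay.

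We take each branch on its maximal interval. At an end $\lambda_*\in(0,\infty)$ the branch converges to a point $P$ on its threshold. Near $(1,1)$, an even eigenvalue would make
$$(\mathfrak a_0-\ell_0\mathfrak b_0)\wedge(\mathfrak a_1-\ell_1\mathfrak b_1)=-\ell_0\big(\mathfrak b_0\wedge\mathfrak a_1+o(1)\big)$$
vanish. So no even branch ends there. Hence (C) or (D) applies at $P$, and near $P$ the branch satisfies
$$\mathfrak a=\ell_j\mathfrak b,\tag{2.2}$$
where $j$ is the channel with $x_j(P)=0$. Letting $x_j\to0$ in (2.2) shows that (H1) fails at $P$. The ends therefore form a discrete set.

The number of internal modes is locally bounded in $\lambda$, since $\mathbf L\ge-\Delta+\min(1,\lambda)-Ce^{-\sigma r}$ and $\mathbf L^{\rm o}\ge-\Delta+1-Ce^{-\sigma r}$. So only finitely many branches lie over a compact interval. By Proposition 2.2, every branch has a finite right end, and every end lies in
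$$\{\mu=\lambda<1\}\cup\{\mu=1<\lambda<4\}\ \ \text{(even)},\qquad \{\mu=1>\lambda\}\ \ \text{(odd)}.\tag{2.3}$$

**Lemma 2.7.** *Let $P$ be an end of a branch, and let $P_n\to P$ along the branch.*

1. *If $f$ is holomorphic near $P$ and $f(P_n)=0$ for all $n$, then $f\equiv0$.*
2. *Suppose $P=(\frac14,\frac14)$, and $\tilde x=1-4\mu>0$ on the branch near $P$. Let $f_0,f_1$ be holomorphic near $P$ and real at real points. If $f_0+f_1\log\tilde x$ vanishes at all $P_n$, then $f_0\equiv f_1\equiv0$.*

*Proof.* For an even branch, $\mathfrak a=\mathfrak b=0$ forces the point to lie in $\mathcal Z$, by (C). For an odd branch it never happens. So $(\mathfrak a,\mathfrak b)\ne0$ on the branch near $P$, and (1) follows from (2.2) and Lemma 2.4. In particular, a nonzero meromorphic germ at $P$ is finite and nonzero on the branch near $P$.

For (2), by (1) we may suppose $f_1\not\equiv0$ and seek a contradiction. Consider the closed meromorphic forms
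$$\Theta_1=\frac{dx_0}{x_0}+2\,d\Big(\frac{\mathfrak a}{\mathfrak b}\Big),\qquad \Theta_2=\frac{d\tilde x}{\tilde x}+d\Big(\frac{f_0}{f_1}\Big).$$
By (2.2), $\Theta_1$ annihilates the tangent of the branch. By Rolle's theorem, so does $\Theta_2$ at points tending to $P$. Hence $\Theta_1\wedge\Theta_2\equiv0$ by (1).

The form $\Theta_1$ is nonzero, since it has a period around $\{x_0=0\}$. So $\Theta_2=h\Theta_1$ with $h$ meromorphic, and $dh\wedge\Theta_1=0$. Thus $h$ is constant on the branch, and hence constant by (1). On a small loop around a generic point of $\{\tilde x=0\}$, however, $\Theta_2$ has period $2\pi i$ and $\Theta_1$ has period $0$. ∎

**Corollary 2.8.** *Condition (H2) holds at $\lambda=1$, and outside a discrete set.*

*Proof.* Odd eigenvalues are simple, and they occur only for $\lambda<1$. A double even eigenvalue forces $\mathfrak g_u=0$, which is handled by Lemma 2.3 and Proposition 2.5.

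Suppose an even branch meets an odd branch $\mu_{\rm o}(\lambda)$ at couplings that accumulate in $(0,\infty)$. Even energies lie below $\lambda$, so by (2.3) these coincidences cannot approach an end of the odd branch. Either they accumulate at an end of the even branch, or by analyticity the two branches agree up to such an end. In both cases $f=\mu-\mu_{\rm o}(\lambda)$ contradicts Lemma 2.7(1). ∎

## 3. The Fermi Golden Rule

In this section a tilde denotes evaluation at $(\lambda,4\mu)$. We put $\tilde x=1-4\mu$.

### 3.1. The coefficient as a function of two variables

Let $Y$ be admissible at energy $\mu$, and let $\Psi=(\Psi_0,\Psi_1)\in\tilde{\mathcal R}$. From $\mathcal P_3$ and $\operatorname{div}c=U\beta$ we obtain
$$-N_2(Y)\cdot\Psi=\begin{cases}\big(U\gamma^2-2b\alpha\gamma+\frac{3\lambda}2U\alpha^2\big)\Psi_0+(2U\alpha\gamma-b\alpha^2)\Psi_1,&Y\text{ even},\\[2pt] \big(Uc^2+(\frac\lambda2-1)U\beta^2-2c\beta'\big)\Psi_0-b\beta^2\Psi_1,&Y\text{ odd}.\end{cases}\tag{3.1}$$
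Define
$$\mathcal T(Y;\Psi)=-\lim_{\varepsilon\to0^+}\int e^{-\varepsilon r^2}N_2(Y)\cdot\Psi .$$
This is quadratic in $Y$ and linear in $\Psi$. If $Y$ is an internal mode and $\Psi$ grows subexponentially, the integral converges absolutely.

**Lemma 3.1.** *The limit exists and is holomorphic near each of the following sets.*

- *$\Sigma_1=\{\mu=\lambda<1\}$, with $Y=\Phi$ even. Here $\Psi=\tilde{\mathfrak g}_1^\perp$ if $\lambda<\frac14$, and $\Psi\in\tilde{\mathcal R}$ is arbitrary otherwise.*
- *$\Sigma_2=\{(1,1)\}$, with $Y\in\mathcal R$ and $\Psi\in\tilde{\mathcal R}$ arbitrary.*
- *$\Sigma_3=\{1\le\mu<\lambda<4\}$, with $Y=\Phi$ even and $\Psi$ arbitrary.*
- *$\Sigma_4=\{\mu\ge1,\ \lambda<4\}$, with $Y=\Phi$ odd and $\Psi$ arbitrary.*

*Proof.* Insert (A), (C) and (D) into (3.1). In a small complex neighbourhood, every term that contains a remainder, or a factor $b$ or $1-U$, is absolutely integrable. What remains on $r>1$ is a sum of products of three free solutions.

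In each product the factor from $\Psi$ oscillates, and its wave number exceeds the sum of the other two. On $\Sigma_1$ only $\alpha^2\Psi_0$ remains, and the inequality is $\sqrt{3\lambda}>0$. On $\Sigma_2$ it is $\sqrt3>0$. On $\Sigma_3$ and $\Sigma_4$ only terms with $\Psi_0$ remain, and the inequality is $\sqrt{4\mu-\lambda}>2\sqrt{\mu-1}$, that is, $\lambda<4$.

Split the factor from $\Psi$ into Hankel functions, and rotate the two contours to the rays $1+se^{\pm i\pi/8}$, $s\ge0$. On these rays the Gaussian is bounded and the integrands decay exponentially, locally uniformly in $(\lambda,\mu)$. ∎

On each branch and at its ends, channel $0$ is open at energy $4\mu$. We put
$$\mathfrak t=\mathcal T(\Phi;\tilde{\mathfrak g}_1^\perp)\quad\text{near points with }\tilde x>0,$$
$$\mathfrak t_a=\mathcal T(\Phi;\tilde{\mathfrak a}_1^\perp),\quad \mathfrak t_b=\mathcal T(\Phi;\tilde{\mathfrak b}_1^\perp)\quad\text{near points with }\tilde x\le0 .$$
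Where all three are defined,
$$\mathfrak t=\mathfrak t_a-\tfrac12\tilde x\log\tilde x\;\mathfrak t_b.\tag{3.2}$$

### 3.2. Non-vanishing

**Proposition 3.2.** *Let $P$ be an end of a branch. If $\tilde x(P)>0$, then $\mathfrak t\not\equiv0$ near $P$. If $\tilde x(P)\le0$, then $(\mathfrak t_a,\mathfrak t_b)\not\equiv0$ near $P$.*

*Proof.* Suppose not. Since $\tilde{\mathfrak c}\not\equiv0$, the identity $\mathfrak t_a\equiv\mathfrak t_b\equiv0$ on an open set means that $\mathcal T(\Phi;\cdot)\equiv0$ on all of $\tilde{\mathcal R}$.

*Step 1. We have $\mathcal T(\Phi;\cdot)\equiv0$ near $\Sigma_3$ or near $\Sigma_4$.* If $P$ lies in one of these sets, this follows from their connectedness. By (2.3), the only other case is $P\in\Sigma_1$.

In that case continue the identity along $\Sigma_1$. If the point $\lambda=\frac14$ has to be crossed, use (3.2) and the observation preceding Lemma 2.4. We find that $\mathcal T(\Phi;\cdot)$ vanishes near points of $\Sigma_1$ arbitrarily close to $(1,1)$.

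Near $(1,1)$ we have $\Phi=\mathfrak a_1^\perp-\ell_1\mathfrak b_1^\perp$. So $\mathcal T(\Phi;\Psi)$ is a quadratic polynomial in $\ell_1$ whose coefficients are holomorphic at $(1,1)$. Continuing around $x_1=0$ shows that all three coefficients vanish. By Lemma 2.3, $\mathfrak a_1^\perp$ and $\mathfrak b_1^\perp$ span $\mathcal R$. Hence $\mathcal T\equiv0$ on $\mathcal R\times\tilde{\mathcal R}$ near $(1,1)$, and therefore $\mathcal T(\Phi;\cdot)\equiv0$ near $\Sigma_3$.

*Step 2. The singularity at $\lambda=4$.* Fix $\mu\in(1,4)$ such that $(4,\mu)\notin\mathcal Z$ and $\lambda\mapsto\mathfrak c(\lambda,4\mu)$ does not vanish identically near $4$. Put $k=\sqrt{\mu-1}$ and $\tilde k=\sqrt{4\mu-\lambda}$. For $\lambda$ near $4$, the tail of $\gamma$ or $c$ in $\Phi$ is
$$A_+H^{(1)}_1(kr)+A_-H_1^{(2)}(kr),\qquad A_-=\overline{A_+}\ne0 .$$
Take $\Psi=\mathfrak f^\perp$, where $\mathfrak f$ is the coefficient of $H_0^{(2)}(\tilde kr)$ in channel $0$. Up to a nonzero constant, the tail of $\Psi_0$ is $\tilde{\mathfrak c}\,H_0^{(1)}(\tilde kr)$.

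In the proof of Lemma 3.1, all terms are now analytic at $\lambda=4$ except the one containing $A_-^2$. Thus for $\lambda<4$,
$$0=\mathcal T(\Phi;\Psi)=\tilde{\mathfrak c}\,A_-^2\,\mathcal J(\lambda)+(\text{analytic at }\lambda=4),$$
where
$$\mathcal J(\lambda)=\int_1^{1+e^{i\pi/8}\infty}e^{i(\tilde k-2k)r}\,r^{-1/2}\big(C(\lambda)+O(|r|^{-1})\big)\,dr .$$
In the even case the integrand comes from $\gamma^2\Psi_0$, so $C(4)\ne0$. In the odd case, $\beta\sim-ikc$ and $\beta'\sim-k^2c$ for this part of the tail. Then (3.1) contributes the additional factor $1+(3-\frac\lambda2)k^2$, and again $C(4)\ne0$.

Since $\tilde k-2k$ has a simple zero at $\lambda=4$, we get $\mathcal J\sim C'(4-\lambda)^{-1/2}$ with $C'\ne0$. So $\tilde{\mathfrak c}A_-^2\mathcal J$ is asymptotic to a nonzero multiple of $(4-\lambda)^{n-1/2}$ for an integer $n$. It cannot be analytic at $4$. ∎

### 3.3. Proof of Theorem 1.2

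The first statement is Proposition 2.2. Conditions (H1) and (H2) are Corollaries 2.6 and 2.8. It remains to prove (H3) on a single branch.

By Lemma 2.7(1), applied at the ends of the branch, the couplings at which $\tilde x=0$ form a discrete set. Define $\mathfrak t,\mathfrak t_a,\mathfrak t_b$ along the whole branch by using its analytic eigenfunction in place of $\Phi$. Near an end this changes them only by a nonzero factor. Call a coupling *bad* if $\tilde x>0$ and $\mathfrak t=0$, or if $\tilde x\le0$ and $\mathfrak t_a=\mathfrak t_b=0$. If $\tilde x\ne0$ and the coupling is not bad, then (H3) holds for this mode.

Suppose bad couplings accumulate at an interior point of the branch. Then all nearby couplings are bad. If $\tilde x\ne0$ at that point, this follows from analyticity. If $\tilde x=0$ there, it follows from (3.2) and the observation preceding Lemma 2.4. By connectedness the whole branch is then bad, up to its right end.

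So if the bad couplings are not discrete, they accumulate at an end $P$. By Lemma 2.7(1), $\tilde x$ has a fixed sign on the branch near $P$.

- If this sign is negative, Lemma 2.7(1) gives $\mathfrak t_a\equiv\mathfrak t_b\equiv0$ near $P$.
- If $\tilde x(P)>0$, it gives $\mathfrak t\equiv0$ near $P$.
- Otherwise $P=(\frac14,\frac14)$, and (3.2) with Lemma 2.7(2) gives $\mathfrak t_a\equiv\mathfrak t_b\equiv0$ near $P$.

Each case contradicts Proposition 3.2. ∎

## 4. Estimates for the Nonlinear Evolution

Fix $\lambda\ne4$ satisfying (H1)–(H3). Constants may depend on $\lambda$.

### 4.1. Global existence and spectral decomposition

Gauss' law says that $p=\Pi p+G\chi$ with $(-\Delta+U^2+U\alpha)\chi=-Jv\cdot\Pi p$. So $p\in L^2$ and $A_0\in H^2(\mathbb R^2)$ are smooth functions of small $(v,\Pi p)\in H\times L^2$. Applying $\Pi$ to (1.2) gives a Klein–Gordon system with a smooth nonlinearity on the energy space, which is locally well posed.

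This system is equivalent to (1.2)–(1.3). The first equation of (1.2) is recovered from (1.4). The residual of the second lies in the range of $G$. By Gauss' law and gauge invariance it is annihilated by $G^*+Jv\,\cdot$, so it vanishes.

The conserved energy relative to the vortex is
$$\tfrac12\|p\|^2+\tfrac12\langle\mathbf Mv,v\rangle+\int(\mathcal P_3+\mathcal P_4).$$
By Proposition 2.2, $\mathbf M\ge\mu_*$ on $\ker G^*$. Also $\mathbf M+\Delta-r^{-2}$ is bounded. The energy is therefore coercive, the solution is global, and $\|v\|_H+\|p\|\lesssim\delta$.

Write
$$v=v_d+\eta,\qquad v_d=\sum_j(\operatorname{Re}z_j)\mathbf Y_j,\qquad p=-\sum_j\omega_j(\operatorname{Im}z_j)\mathbf Y_j+\vartheta,$$
with $\eta,\vartheta\perp\mathbf Y_j$. Fix a small $\sigma>0$ such that the modes and the exponentially decaying coefficients are $O(e^{-4\sigma r})$ at infinity. Put $\|f\|_\sigma=\|e^{-\sigma r}f\|$ and
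$$y^2=\|\eta\|_\sigma^2+\|\eta'\|_\sigma^2+\|\eta/r\|_\sigma^2+\|\vartheta\|_\sigma^2,\qquad \mathfrak n=|z|^2+\delta y .$$
Since $-\Delta+U^2$ is strictly positive and $\sigma$ is small, $\Pi$ is bounded for $\|\cdot\|_\sigma$. For the same reason, (1.4) gives
$$\|\rho A_0\|+\|\rho A_0'\|+\|\rho A_0\|_{L^\infty}\lesssim\|\rho\,Jv\cdot p\|\tag{4.1}$$
for every bounded weight $\rho>0$ with $|\rho'|\le\sigma\rho$. With $\rho=e^{-\sigma r}$ the right side is $O(\mathfrak n)$. It follows that
$$\begin{gathered}\partial_t\eta=\vartheta+GA_0+A_0J\eta+f_1,\qquad \partial_t\vartheta=-\mathbf M\eta+N(\eta)+A_0J\vartheta+f_2,\\ G^*\eta=0,\qquad G^*\vartheta=-Jv\cdot p=f_3-J\eta\cdot\vartheta ,\end{gathered}\tag{4.2}$$
where
$$\|e^{2\sigma r}f_1\|_H+\|e^{2\sigma r}f_2\|+\|e^{2\sigma r}f_3\|+\sum_j|\dot z_j-i\omega_jz_j|\lesssim\mathfrak n .\tag{4.3}$$
Indeed, each term of $f_1,f_2,f_3$ is at least quadratic and contains a factor $\mathbf Y_j$ or $\mathbf Y_j'$.

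The time derivatives computed below are justified by viewing (4.2) as a linear system with a source in $C_t(H\times L^2)$, and approximating the data and the source.

### 4.2. The virial estimate

Let $R_0$ be large, and let $R(t)\ge R_0$ be any function for which $R^2$ is $1$-Lipschitz. Put
$$\varrho=\sqrt{R^2+r^2},\quad s=\Big(\frac{\varrho}{R_0}\Big)^{1/4},\quad X=\Big(2-\frac1s\Big)\frac r\varrho,\quad w=X',\quad \kappa=\frac1{\varrho^2w},\quad \mathfrak e=\frac{s^3}{\varrho^3}.$$
Then $\varrho^3w=(2-s^{-1})R^2+r^2/(4s)$. The following bounds hold uniformly in $R_0$ and $R(t)$:
$$\begin{gathered}1\lesssim(\varrho w)^{-1}\lesssim\min(s,\langle r\rangle^{1/4}),\qquad Rw\gtrsim\langle r/R_0\rangle^{-2},\qquad |w'|\lesssim w/\varrho,\\ X/r\simeq\operatorname{div}X\simeq\varrho^{-1},\qquad |(\operatorname{div}X)'|\lesssim\varrho^{-2},\qquad |\Delta\operatorname{div}X|+|\partial_tw|+|\partial_tX|/r\lesssim\varrho^{-3}.\end{gathered}\tag{4.4}$$

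To separate the slowly varying part of $\vartheta$, we use the operator
$$Qf(r)=\int_0^\infty e^{-h}f(r+h)\,dh,\qquad (Qf)'=Qf'=Qf-f .$$
By Minkowski's inequality, $Q$ is bounded on $L^2(\rho\,r\,dr)$ whenever $|\rho'|\le\rho$. This includes the weights $1,w,\kappa,\mathfrak e$ and $e^{\pm4\sigma r},e^{-2\sigma r}$. Put $\xi=Q\vartheta$ and $Z=(\eta,\xi)$. Then
$$\vartheta=\xi-\xi',\qquad \|Z\|+\|Z'\|\lesssim\delta,\qquad |Z|^2\lesssim\delta^2/r .$$
With $\nabla Z=(\nabla\eta,\nabla\xi)$, define
$$\mathcal D=\int_{r>1}w|\nabla Z|^2+R^{-1}y^2,\qquad \mathcal F=\int\mathfrak e|Z|^2,$$
and the pointwise quantities
$$g=|Z'|+1_{r>1}|\nabla Z|+|Z|/\varrho,\qquad S=|Z|^2+\big(|\eta|+1_{r>1}|\xi|\big)|Z'|+|A_0|+|A_0'| .$$

**Lemma 4.1.** *We have $\int wg^2\lesssim\mathcal D+\mathcal F$ and $\int\kappa S^2\lesssim\delta^2(\mathcal D+\mathcal F)+R^{-1}|z|^4$.*

*Proof.* The first bound follows from $\|Z'\|_\sigma\lesssim y$ and $w\varrho^{-2}\lesssim\mathfrak e$.

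For the second bound, the middle term of $S$ is handled by $|\eta|^2+1_{r>1}|\xi|^2\lesssim\delta^2\langle r\rangle^{-1}$ and $\kappa\lesssim\langle r\rangle^{1/2}w$.

For $|Z|^4$, split into the disc $r<R$ and dyadic annuli outside it. The weights are comparable to constants on each piece. Let $m$ and $d$ be the integrals of $|Z|^2$ and $|Z'|^2$ over a piece, so that $m\lesssim\delta^2$. On the disc, $\kappa\simeq w$, and Ladyzhenskaya's inequality gives $\int|Z|^4\lesssim m(d+m/R^2)$. On an annulus, radial symmetry gives $|Z|^2\lesssim\sqrt{md}/\varrho+m/\varrho^2$. Hence
$$\kappa\int|Z|^4\lesssim\delta^2\Big(wd+\frac{\kappa^2}{\varrho^2w}m+\frac{\kappa}{\varrho^2}m\Big)\lesssim\delta^2(wd+\mathfrak em).$$
Summing over the pieces bounds $\int\kappa|Z|^4$.

For $A_0$, use (4.1) with $\rho=\sqrt\kappa$, together with $|Jv\cdot p|\lesssim|\eta|(|Z|+|Z'|)+|f_3|$ and (4.3). ∎

Call a quantity *negligible* if, for every $\varepsilon>0$, it is bounded by
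$$\big(\varepsilon+C_\varepsilon(\delta+R_0^{-1})\big)\mathcal D+C_\varepsilon\big(\mathcal F+R^{-1}|z|^4\big).$$
By (4.4) we have $\varrho^{-1}=\sqrt{\kappa w}\lesssim\kappa$, $\varrho^{-4}\lesssim w\mathfrak e$ and $\varrho^{-2}\lesssim w/R_0$. Lemma 4.1 and Cauchy–Schwarz then show that
$$\int\varrho^{-1}S(S+g),\qquad\int\varrho^{-2}(|Z|+g)g,\qquad\delta\int wg^2,\qquad R^{-1}\mathfrak n(\mathfrak n+y)\tag{4.5}$$
are negligible. This remains true when $Q$ is applied to some of the factors.

**Proposition 4.2.** *For small $\delta$ and large $R_0$ there is a functional $\mathcal V=O(\delta^2)$ with*
$$\dot{\mathcal V}\ge c_0\mathcal D-CR^{-1}\big(\|\eta\|_\sigma^2+|z|^4\big)-C\mathcal F .$$
*The constants $c_0,C>0$ do not depend on $\delta$, $R_0$ or $R(t)$.*

*Proof.* Let $\zeta\ge0$ be a smooth cutoff, equal to $0$ for $r\le1$ and to $1$ for $r\ge2$.

*Step 1. The momentum.* The operator $\Lambda=X\partial_r+\frac12\operatorname{div}X$ is skew-symmetric. For $\mathcal V_1=-\langle\vartheta,\Lambda\eta\rangle$, equation (4.2) gives
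$$\dot{\mathcal V}_1=\langle\mathbf M\eta,\Lambda\eta\rangle-\langle N(\eta),\Lambda\eta\rangle-\mathcal G-\langle f_2,\Lambda\eta\rangle-\langle\vartheta,\Lambda f_1\rangle-\langle\vartheta,\dot\Lambda\eta\rangle,$$
where $\mathcal G=\langle\vartheta,\Lambda GA_0\rangle+\langle J\eta\cdot\vartheta,XA_0'\rangle$. The last three terms are negligible by (4.3)–(4.5).

Commute $\Lambda$ with $G$ and use Gauss' law in (4.2). The terms containing $J\eta\cdot\vartheta\,XA_0'$ cancel, which leaves
$$\mathcal G=\langle f_3,\Lambda A_0\rangle-\tfrac12\langle J\eta\cdot\vartheta,A_0\operatorname{div}X\rangle+\langle\vartheta_\beta,XU'A_0\rangle-\big\langle\vartheta_c,\,wA_0'+\tfrac12A_0(\operatorname{div}X)'\big\rangle .$$
Write $\vartheta_c=\xi_c-\xi_c'$, and integrate $\langle\xi_c,wA_0'\rangle$ by parts on $r>1$. Every resulting term is bounded by (4.5), so $\mathcal G$ is negligible.

Write $\mathbf M=-\Delta+V$ and $\mathbf M_\infty=\operatorname{diag}(\lambda,1,1,1)$. Then
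$$\langle\mathbf M\eta,\Lambda\eta\rangle=\int\big(w|\eta'|^2-\tfrac14|\eta|^2\Delta\operatorname{div}X-\tfrac12X\,\eta\cdot V'\eta\big).$$
Near the origin, $V-r^{-2}$ is smooth. At infinity, $V-\mathbf M_\infty-r^{-2}\operatorname{diag}(0,1,0,1)$ decays exponentially, as does its derivative. Therefore
$$\langle\mathbf M\eta,\Lambda\eta\rangle\ge c_1\mathcal D_1-CR^{-1}\|\eta\|_\sigma^2-C\mathcal F,\qquad \mathcal D_1:=\int w|\nabla\eta|^2+R^{-1}\big(y^2-\|\vartheta\|_\sigma^2\big).$$

Finally, let $\mathcal P=\mathcal P_3+\mathcal P_4$, evaluated at $(r,\eta,\eta')$. Homogeneity and an integration by parts give
$$-\langle N(\eta),\Lambda\eta\rangle=\int\Big(\big(\tfrac12\mathcal P_3+\mathcal P_4\big)\operatorname{div}X-X\partial_r\mathcal P+\big(w\eta'+\tfrac12(\operatorname{div}X)'\eta\big)\cdot\partial_{\eta'}\mathcal P\Big),$$
where $\partial_r$ acts only on the coefficients. The exponentially localized terms are $O(R^{-1}\delta y^2)$. The quartic terms, and the terms containing a derivative, are covered by (4.5). Since $Q\eta-\eta=Q\eta'$, what remains up to negligible terms is
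$$\tfrac12\int\zeta\,\mathcal C(Q\eta)\operatorname{div}X,\qquad \mathcal C(v)=\alpha\big(\gamma^2+c^2+\tfrac\lambda2(\alpha^2+\beta^2)\big).\tag{4.6}$$

*Step 2. The normal form.* Along solutions of $\ddot q+\mathbf M_\infty q=0$ in $\mathbb R^4$, the frequencies in $\mathcal C(q)$ are $\pm\sqrt\lambda$, $\pm3\sqrt\lambda$ and $\pm\sqrt\lambda\pm2$. None is zero, because $\lambda\ne4$. So there is a homogeneous cubic polynomial $\mathcal B(q,\dot q)$ whose time derivative along these solutions is $\mathcal C(q)$. Put
$$\mathcal V_2=-\tfrac12\int\zeta\,\mathcal B(Q\eta,\xi)\operatorname{div}X .$$
Apply $Q$ to (4.2) and use $Q\eta''=Q\eta'-\eta'$. On $r>1$ this gives
$$\begin{aligned}|\partial_tQ\eta-\xi|&\lesssim Q(S+|f_1|),\\ |\partial_t\xi+\mathbf M_\infty Q\eta|&\lesssim g+Q\big(g+S+|f_2|+e^{-4\sigma r}|\eta|\big).\end{aligned}$$
There the gradient of $\mathcal B$ is both $O(S+QS)$ and $O(\delta(|Q\eta|+|\xi|))$. We use the second bound against the exponentially localized terms, and the first against the others. Hence $\dot{\mathcal V}_2$ cancels (4.6) up to negligible terms.

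*Step 3. Control of the momentum variable.* Put
$$\mathcal V_3=\int\zeta w\,\nabla\xi\cdot\nabla Q\eta+R^{-1}\langle e^{-2\sigma r}\vartheta,\eta\rangle .$$
On $r>1$ we have $|\nabla Qf|\lesssim|f|+Q|f|$ and $|\nabla Q\eta|\lesssim|\nabla\eta|+Q|\eta'|$. So the nonlinear terms of (4.2), and the time derivatives of the weights, contribute negligibly to $\dot{\mathcal V}_3$. The term $-\mathbf M\eta$ contributes $O(\mathcal D_1)$, after one integration by parts in the part containing $\eta''$. Thus, up to negligible terms,
$$\dot{\mathcal V}_3\ge\int\zeta w|\nabla\xi|^2+R^{-1}\|\vartheta\|_\sigma^2-C\mathcal D_1 .$$

Take $\mathcal V=\mathcal V_1+\mathcal V_2+c_2\mathcal V_3$ with $c_2>0$ small. Then choose $\varepsilon$, and finally $\delta$ and $R_0^{-1}$, small. The bound $\mathcal V=O(\delta^2)$ follows from $X\le2$. ∎

### 4.3. Local estimates

**Lemma 4.3.** *For every $\varepsilon>0$, if $\delta$ and $R_0^{-1}$ are small enough, then for all $T>0$*
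$$\int_0^TR^{-1}\|\eta\|_\sigma^2\,dt\le\varepsilon\int_0^T\mathcal D\,dt+C_\varepsilon\int_0^TR^{-1}|z|^4\,dt+C_\varepsilon\delta^2 .$$

*Proof.* We claim that for some $L=L(\varepsilon)$,
$$\|f\|_\sigma\le\varepsilon\|\langle r/L\rangle^{-1}\nabla f\|+L\|(\mathbf M-\tau^2)f\|_\sigma\tag{4.7}$$
whenever $\tau$ is real, $|\tau|\le1/\varepsilon$, $f\in H$, $G^*f=0$ and $f\perp\mathbf Y_j$.

Otherwise there are counterexamples $(f_n,\tau_n)$ with $L=n$ and $\|f_n\|_\sigma=1$. By elliptic estimates the $f_n$ are locally bounded in $H$, and the gradient bound gives $|f_n|\lesssim\langle r\rangle$. So a subsequence converges in $\|\cdot\|_\sigma$. The limit is a nonzero admissible solution with $\nabla f\in L^2$ that is orthogonal to all modes. This contradicts (H1).

With $\varpi=\Pi\vartheta$, equations (4.1)–(4.3) give
$$\partial_t\eta=\varpi+g_1,\qquad \partial_t\varpi=-\mathbf M\eta+g_2,\qquad \|g_1\|_\sigma+\|g_2\|_\sigma\lesssim\mathfrak n .$$
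Let $\psi=R^{-1/2}\chi_T$, where the cutoff $\chi_T$ equals $1$ on $[0,T]$ and is supported in $[-1,T+1]$. The Fourier transform in time satisfies
$$(\mathbf M-\tau^2)\widehat{\psi\eta}=i\tau(\psi g_1+\dot\psi\eta)^\wedge+(\psi g_2+\dot\psi\varpi)^\wedge .$$
Use (4.7) for $|\tau|\le1/\varepsilon$, and $1\le\varepsilon|\tau|$ otherwise. Plancherel's theorem gives
$$\int\psi^2\|\eta\|_\sigma^2\,dt\lesssim\varepsilon^2\int\psi^2\big(\|\langle r/L\rangle^{-1}\nabla\eta\|^2+y^2\big)dt+C_\varepsilon\int\big(\psi^2\mathfrak n^2+\dot\psi^2y^2\big)dt .$$
Times outside $[0,T]$ contribute $O_\varepsilon(\delta^2)$. On $[0,T]$ the first integrand on the right is $O(\mathcal D)$ once $R_0\ge L$, by (4.4), and $|\dot\psi|\le R_0^{-2}\psi$. The lemma follows. ∎

**Lemma 4.4.** *For every $\varepsilon>0$, if $\delta$ and $R_0^{-1}$ are small enough, then for all $T>0$*
$$\int_0^TR^{-1}|z|^4\,dt\le\varepsilon\int_0^T\mathcal D\,dt+C_\varepsilon\delta^2 .$$

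*Proof.* Fix $j$ and put $\tau=2\omega_j$. Let $\Psi$ be a real solution as in (H3). Since $\tau^2>\lambda$ and $\Psi$ is even, it is orthogonal to all modes. Let $\Psi_L=\chi(r/L)\Psi$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $F_L=(\mathbf M-\tau^2)\Psi_L$.

Since $\tau^2$ is not a threshold, $\Psi$ is, up to exponentially small terms, a sum of oscillating exponentials times symbols of order $-\frac12$. An integration by parts therefore gives $\int_r^\infty F_L(h)\,h\,dh=O(L^{-1/2})$, uniformly in $r$. Integrating by parts once more on $[1,2L]$, we get for $R_0\ge L$
$$|\langle\eta,F_L\rangle|^2\lesssim L^{-1}\Big(|\eta(1)|+\int_1^{2L}|\eta'|\,dr\Big)^2\lesssim\frac{\log L}L\,R\,\mathcal D .\tag{4.8}$$

Let $z^{\mathfrak m}$ run over the quadratic monomials in $(z,\bar z)$, and let $\nu_{\mathfrak m}$ be their frequencies. Put $h=\langle\vartheta+i\tau\eta,\Psi_L\rangle$. Since $G^*\Psi_L=0$,
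$$\dot h=i\tau h+\sum_{\mathfrak m}T_{\mathfrak m,L}\,z^{\mathfrak m}-\langle\eta,F_L\rangle+O_L\big(\delta(y+|z|^2)\big).$$
As $L\to\infty$, the sum converges coefficientwise to $\langle N_2(v_d),\Psi\rangle$.

Let $\Gamma_j(z)$ be the part of the sum with $\nu_{\mathfrak m}=\tau$. By (H3), the limiting coefficient of $z_j^2$ is nonzero. By (H2), every other monomial of frequency $2\omega_j$ contains a mode of frequency greater than $\omega_j$. Taking the highest mode with $z_j\ne0$ shows that the limiting polynomials have no common zero $z\ne0$. By homogeneity,
$$\sum_j|\Gamma_j(z)|^2\gtrsim|z|^4$$
uniformly for large $L$.

Remove the other monomials by setting $\tilde h=h-\sum_{\nu_{\mathfrak m}\ne\tau}T_{\mathfrak m,L}z^{\mathfrak m}/(i(\nu_{\mathfrak m}-\tau))$. By (4.3),
$$\frac d{dt}\operatorname{Re}\big(\tilde h\,\overline{\Gamma_j}\big)=|\Gamma_j|^2+O\big(|z|^2|\langle\eta,F_L\rangle|\big)+O_L\big(\delta(y^2+|z|^4)\big).$$
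Sum over $j$, multiply by $R^{-1}$ and integrate in time. The derivative of $R^{-1}$ costs $O_L\big(R_0^{-2}R^{-1}(y^2+|z|^4)\big)$. In view of (4.8), it suffices to choose $L$ large, and then $\delta$ and $R_0^{-1}$ small. ∎

Integrate Proposition 4.2. Apply Lemma 4.3, and then Lemma 4.4 with a smaller $\varepsilon$. This fixes $\delta_0$ and a lower bound for $R_0$, both depending only on $\lambda$, and yields
$$\int_0^\infty\big(\mathcal D+R^{-1}|z|^4\big)\,dt\lesssim\delta^2+\int_0^\infty\mathcal F\,dt .\tag{4.9}$$

### 4.4. Proof of Theorem 1.3

By time reversal it is enough to consider $t\to+\infty$. Since $|\eta|^2\lesssim\delta^2/r$, it suffices to show that $y^2+|z|^4\to0$.

By (4.2), this quantity has a bounded time derivative. If it does not tend to zero, there are $c_*>0$ and times $t_n$ with $t_{n+1}-t_n\to\infty$ such that
$$\int_{|t-t_n|<1}(y^2+|z|^4)\,dt\ge c_* .$$
The measures $\nu_n=|Z'(t_n+t,r)|^2\,r\,dr\,dt$ on $\mathbb R\times[0,\infty)$ are locally uniformly bounded. After passing to a subsequence, they converge vaguely to a measure $\nu$. Put $\Omega_L=\{|t|<L^2,\ r<L\}$ and
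$$F_n(R_0)=R_0^{1/4}\iint(R_0^2+|t|+r^2)^{-9/8}\,|Z(t_n+t,r)|^2\,r\,dr\,dt\lesssim\delta^2 .$$

Fix $R_0$, and discard finitely many $t_n$ so that the intervals $|t-t_n|<R_0^2$ are disjoint subsets of $(0,\infty)$. Apply (4.9) with
$$R(t)^2=R_0^2+\operatorname{dist}(t,\{t_1,\dots,t_N\}).$$
On these intervals $R\simeq R_0$, and $w\simeq R_0^{-1}$ for $r<R_0$. Hence
$$\sum_{n\le N}\big(c_*+\nu_n(\Omega_{R_0})\big)\lesssim R_0\delta^2+\sum_{n\le N}F_n(R_0).$$
Dividing by $N$ and letting $N\to\infty$ gives
$$c_*+\nu(\Omega_{R_0})\lesssim\limsup_{n\to\infty}F_n(R_0)\lesssim\delta^2 .\tag{4.10}$$
This holds for all large $R_0$, so $\nu$ is a finite measure.

We use this to improve the bound on $F_n$. Let $K\ge1$. The part of $F_n$ outside $\Omega_{KR_0}$ is $O(K^{-1/4}\delta^2)$. For the part inside, note that $(r|Z|^2)'\ge-2r|Z||Z'|$. So for $r<L$,
$$r|Z(r)|^2\lesssim\frac{\delta^2}L+\int_r^{2L}|Z||Z'|\,h\,dh .$$
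Take $L=K^4R_0$ and integrate over $r<KR_0$. With $\chi_{R_0}=\min(r/R_0,1)$, this gives
$$\int_{r<KR_0}|Z|^2\lesssim K^{-3}\delta^2+\delta KR_0\Big(\int_{r<2K^4R_0}\chi_{R_0}^2|Z'|^2\Big)^{1/2}.$$
The weight in $F_n$ is at most $R_0^{-2}$. Integrating over $|t|<K^2R_0^2$ and letting $n\to\infty$, we obtain
$$\limsup_{n\to\infty}F_n(R_0)\lesssim K^{-1/4}\delta^2+\delta K^2\Big(\int\chi_{R_0}^2\,d\nu\Big)^{1/2}.$$
Since $\nu$ is finite, the last integral tends to zero as $R_0\to\infty$. So (4.10) gives $c_*\lesssim K^{-1/4}\delta^2$ for every $K$, a contradiction. This proves Theorem 1.3, and with it Theorem 1.1. ∎
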